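\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\app}{\mathrm{app}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{step}{Step}

\begin{document}
\title[Hitchin's equations on degenerating surfaces]{Limits of solutions to Hitchin's equations on degenerating Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which solutions of Hitchin's self-duality equations on a stable noded Riemann surface are limits of smooth solutions on nearby smooth surfaces. In every rank, and for every complex semisimple group, they are exactly the tame solutions whose weights and semisimple residues match at the nodes. No genericity or irreducibility is required, and the nilpotent parts of the residues need not match. For real groups we give a necessary and sufficient condition in terms of holonomy. The main tool is an estimate for the distance from an approximate solution to an exact one, with a constant depending only on the rank.
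\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a hermitian vector bundle of rank $n$ over a Riemann surface. Hitchin's self-duality equations \cite{hi87}
\begin{equation}\label{eq:hit}
F_A^{\perp}+[\Phi\wedge\Phi^*]=0,\qquad \bar\partial_A\Phi=0
\end{equation}
couple a unitary connection $A$, inducing a fixed connection on $\det E$, to a Higgs field $\Phi\in\Omega^{1,0}(\mf{sl}(E))$. The symbol $\perp$ denotes the trace-free part. On a closed surface their solutions correspond to polystable Higgs bundles, by Hitchin and Simpson \cite{hi87,si88}, and to reductive projectively flat connections, by Donaldson and Corlette \cite{do87,co88}. The theory on punctured surfaces is due to Simpson \cite{si90} and, for poles of higher order, to Biquard and Boalch \cite{bibo04}.

\medskip
This article concerns a sequence of smooth surfaces $\Sigma_i$ which degenerates to a surface $\Sigma_0$ with a finite set $\mf p$ of nodes. We ask which solutions on $\Sigma_0^\times=\Sigma_0\setminus\mf p$ are limits of solutions on $\Sigma_i$. Harmonic maps between degenerating surfaces were studied by Wolf \cite{wo91}, and a degeneration of the algebraic moduli space of Higgs bundles was constructed in \cite{bbn16}. The closest result is the gluing theorem of Swoboda \cite[Theorem 1.1]{sw17}. It treats bundles of rank $2$ on surfaces all of whose nodes are separating. It shows that a solution is a limit if it approaches diagonal model solutions at the nodes at a polynomial rate and if, in addition,
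\begin{itemize}
\item[\bf(A1)] the residues of $\Phi$ have nonzero eigenvalues,
\item[\bf(A2)] the two models at each node have opposite parameters,
\item[\bf(A3)] $\det\Phi$ has a simple zero.
\end{itemize}
Kydonakis \cite{ky18,ky21} extended this method to glue solutions with matching models for the groups $\mathrm{Sp}(4,\R)$ and $\mathrm{SO}(p,p+1)$.

\medskip
These are sufficient conditions. We give necessary and sufficient ones. Near a node $p$ write $\Sigma_0=\{zw=0\}$. Use the coordinate $\zeta=-\log z$ on one branch and $\zeta=\log w$ on the other, and put $\Phi=\varphi\,d\zeta$. The first condition is tameness.
\begin{itemize}
\item[\bf(T)] The eigenvalues of $\varphi$ are bounded near every node.
\end{itemize}
Under (T), on each branch the holonomy of $A$ around the node and the endomorphism $\varphi$ converge, up to simultaneous unitary conjugation, to commuting normal matrices $u_{p,\pm}$ and $C_{p,\pm}$ (Proposition \ref{prop:type}). They record the parabolic weights and the semisimple part of the residue. They do not record its nilpotent part. The second condition is that they match.
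\begin{itemize}
\item[\bf(M)] The pairs $(u_{p,+},C_{p,+})$ and $(u_{p,-},C_{p,-})$ are unitarily conjugate for every $p\in\mf p$.
\end{itemize}
Condition (A2) implies (M); the sign is absorbed by our choice of $\zeta$.

\begin{theorem}[Gluing theorem]\label{thm:main}
Let $\Sigma_0$ be a stable noded Riemann surface, and let $\Sigma_i$ be any sequence of smooth surfaces converging to it. Let $E\to\Sigma_0^\times$ have arbitrary rank and degree, and let $E_i\to\Sigma_i$ be the induced bundles (see \S\ref{ss:family}). For a smooth solution $(A,\Phi)$ of Eq.\ \eqref{eq:hit} on $\Sigma_0^\times$ the following are equivalent.
\begin{enumerate}
\item[(i)] For all large $i$ there are smooth solutions $(A_i,\Phi_i)$ on $E_i$ which converge to $(A,\Phi)$ in $C^\infty$ on compact subsets of $\Sigma_0^\times$.
\item[(ii)] The solution $(A,\Phi)$ satisfies (T) and (M).
\end{enumerate}
The same holds with $\SL(n,\C)$ replaced by any connected complex semisimple group, conjugacy in (M) being taken in its maximal compact subgroup.
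\end{theorem}

Thus (A1), (A3), the decay assumption, and the restrictions on the rank and on the nodes can all be dropped. The solution may be reducible. Its holonomies on the two sides of a node need not even be conjugate: for instance, a hyperbolic cusp can be glued to a flat unitary connection. This example is described in \S\ref{ss:example}, where we also show that the stability of $\Sigma_0$ cannot be omitted.

\medskip
We deduce Theorem \ref{thm:main} from a criterion which is valid for all connected linear real semisimple groups $G$. For $|\xi|=1$ the connection $D^\xi=d_A+\xi\Phi+\bar\xi\Phi^*$ is projectively flat. All but finitely many $\xi$ are \emph{generic} for the pairs $(u_{p,\pm},C_{p,\pm})$, in a sense explained in \S\ref{ss:model}. Consider the following condition.
\begin{itemize}
\item[\bf(H)] For some generic $\xi$, the connection $D^\xi$ is on each compact subset of $\Sigma_0^\times$ a $C^\infty$ limit of projectively flat connections whose holonomies around the two branches of every node are conjugate in $G$.
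\end{itemize}

\begin{theorem}\label{thm:real}
Let $G$ be as in \S\ref{ss:equations}, and let $\Sigma_i\to\Sigma_0$, where $\Sigma_0$ need not be stable. A solution on $\Sigma_0^\times$ with group $G$ is a limit of solutions on $\Sigma_i$ with group $G$ if and only if it satisfies (T), (M) and (H). Condition (H) follows from (T) and (M) in each of the following cases:
\begin{enumerate}
\item[(a)] $G$ is complex and $\Sigma_0$ is stable;
\item[(b)] in a suitable gauge, the solution differs from its models at the nodes by $O(e^{-\delta|\operatorname{Re}\zeta|})$ in the metric $|d\zeta|^2$, for some $\delta>0$.
\end{enumerate}
\end{theorem}

Case (b) is the situation of \cite{sw17,ky18,ky21}, now for any $G$ and with no further hypotheses. In those papers an approximate solution is corrected by inverting the linearized equation, and genericity serves to exclude small eigenvalues. We do not linearize. For a projectively flat connection $D=d_A+\Psi$, with $A$ unitary and $\Psi$ hermitian, the remaining equation is $d_A{*\Psi}=0$. We measure its failure by the conformally invariant quantity $\mc E(D)=\int|d_A{*\Psi}|$.

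\begin{theorem}\label{thm:estimate}
There is a constant $c$, depending only on $n$, with the following property. Let $D$ be a projectively flat connection with group $G\subseteq\SL(n,\C)$ on a closed Riemann surface $\Sigma$, and suppose $\mc E(D)\le1$. Then there is a solution $D'=d_{A'}+\Phi'+\Phi'^*$ of Eq.\ \eqref{eq:hit}, on the same bundle and with the same group, such that
\[
\|D'-D\|_{L^1(U)}\le c\,\mc E(D)^{1/2}
\]
for every holomorphically embedded unit disk $U\subset\Sigma$ with its euclidean metric.
\end{theorem}

The exponent $\frac12$ is optimal, as shown at the end of \S\ref{ss:deform}.

\medskip
Here is the plan of the article. Section \ref{sec:moduli} fixes the setting and proves that (T), (M) and (H) are necessary. This comes with a compactness statement of the kind left open in \cite{sw17}, which follows from standard estimates of Simpson and Uhlenbeck. The use of a generic $\xi$ to recover the local data from the holonomy is borrowed from the theory of tame harmonic bundles \cite{si90,mo07}. In Section \ref{sec:approx} we construct approximate solutions. A dimension count shows that the holonomies at a node can be made conjugate; related counts appear in \cite{cbs06} and, for $\SL(2,\C)$, in \cite{wh16}. The two sides are then joined by a solution of Nahm's equations, found by Donaldson's variational method \cite{do84}. Section \ref{sec:gluing} proves the three theorems. For Theorem \ref{thm:estimate} we apply Corlette's identity for invariant subbundles \cite{co88} to the graphs of all positive multiples of a gauge transformation, and finish with a truncation argument of Boccardo and Gallou\"et \cite{bg89}. Extracting projections from a large gauge transformation is in the spirit of Uhlenbeck and Yau \cite{uy86}.

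\medskip
We do not obtain a rate of convergence, or a parametrization of all solutions near a given limit. We also do not know whether (H) is automatic for real groups when $\Sigma_0$ is stable.

\section{Solutions on smooth and noded surfaces}\label{sec:moduli}

\subsection{The equations}\label{ss:equations}

Let $G\subseteq\SL(n,\C)$ be a connected real semisimple subgroup which is stable under $g\mapsto g^*$. Complex groups are included, and the main case is $G=\SL(n,\C)$. The group $K=G\cap\SU(n)$ is connected. We write $Y=Y_{\mf k}+Y_{\mf m}$ for the decomposition $\mf g=\mf k\oplus\mf m$ into skew-hermitian and hermitian parts, so that $G=K\exp\mf m$. Matrices carry the Hilbert--Schmidt norm.

Let $E$ be a hermitian bundle with structure group $\U(1)\cdot K$ and with a fixed unitary connection on $\det E$. For $G=\SL(n,\C)$ this is an arbitrary hermitian bundle. Frames are always compatible with the structure group. A \textbf{connection} on $E$ is required to induce the given one on $\det E$ and to have connection forms with trace-free part in $\mf g$. From now on we call it \textbf{flat} if $F_D^\perp=0$. The $G$-valued gauge transformations act by $g\cdot D=gDg^{-1}$. The words \emph{gauge equivalent} and \emph{modulo gauge} refer only to $K$-valued ones.

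Any connection on a hermitian bundle splits as $D=d_A+\Psi$, with $A$ unitary and $\Psi$ hermitian. We put
\[
\Phi=\Psi^{1,0},\qquad \mu(D)=d_A{*\Psi},\qquad \mc E(D)=\int|\mu(D)|,
\]
and identify $D$ with $(A,\Phi)$. Then Eq.\ \eqref{eq:hit} says that $D$ is flat and $\mu(D)=0$. If $D$ is a solution, so is $D^\xi=(A,\xi\Phi)$ for $|\xi|=1$. For a solution with $\Phi=\varphi\,dz$ one has the Bochner formula
\begin{equation}\label{eq:bochner}
\partial_z\partial_{\bar z}|\varphi|^2=|\nabla_z\varphi|^2+|[\varphi,\varphi^*]|^2 .
\end{equation}
The next lemma is standard; part (i) is Simpson's estimate \cite[Lemma 2.7]{si92}.

\begin{lemma}\label{lem:compact}
\textup{(i)} If the eigenvalues of $\varphi$ are bounded by $\Lambda$ on the closed unit disk, then $|\varphi(0)|\le c(n)(1+\Lambda)$.

\textup{(ii)} Let $X$ be a punctured surface without closed components, and let $J_i\to J$ be complex structures converging in $C^\infty_{\mathrm{loc}}$. Let $D_i$ be solutions for $J_i$ on open sets exhausting $X$, and suppose that the eigenvalues of $\Phi_i$ are locally uniformly bounded. Then a subsequence converges modulo gauge in $C^\infty_{\mathrm{loc}}$ to a solution on $X$.
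\end{lemma}

\begin{proof}
Eq.\ \eqref{eq:bochner} gives $\partial_z\partial_{\bar z}\log|\varphi|^2\ge|[\varphi,\varphi^*]|^2/|\varphi|^2$. Since a normal nilpotent matrix vanishes, the right side is at least $c^{-1}|\varphi|^2$ wherever $|\varphi|>c\Lambda$. Evaluating at a maximum of $(1-|z|^2)^2|\varphi|^2$ proves (i). In (ii) it follows that $\Phi_i$ and $F_{A_i}^\perp$ are locally bounded. The bundle has a global frame over $X$, in which the trace-free parts of the $A_i$ are $K$-connections. Uhlenbeck's theorem and elliptic regularity in Coulomb gauge \cite{uh82,we04} give the claim.
\end{proof}

\subsection{The degenerating surfaces}\label{ss:family}

Let $\Sigma_0$ be compact and connected, with complex structure $J_0$ and $\mf p\neq\emptyset$. It is \textbf{stable} if every component of $\Sigma_0^\times$ has negative Euler characteristic. In the coordinate $\zeta=\tau+i\vartheta$ of the introduction, the two punctured branches at $p$ are the \textbf{ends}
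\[
\mc C_p^+=[0,\infty)\times S^1,\qquad \mc C_p^-=(-\infty,0]\times S^1 .
\]
Holonomy around a cylinder is always taken in the direction of increasing $\vartheta$. We write $\Sigma_0(S)$ for the compact surface obtained by removing $\{|\tau|>S\}$ from all ends.

Let $J_i\to J_0$ in $C^\infty$ be complex structures on $\Sigma_0^\times$ which equal $J_0$ on the ends, and let $0\ne t_{p,i}\to0$. The surface $\Sigma_i$ is obtained from $(\Sigma_0^\times,J_i)$ by replacing $\{zw=0\}$ with $\{zw=t_{p,i}\}$ at each node. This is what we mean by $\Sigma_i\to\Sigma_0$. Every sequence of smooth surfaces converging to $\Sigma_0$ in the Deligne--Mumford compactification has this form \cite{hk14}. No relation between the $t_{p,i}$ at different nodes is assumed. The surface $\Sigma_i$ is the union of $\Sigma_0(0)$ and the \textbf{necks} $[0,T_{p,i}]\times S^1$, where $T_{p,i}=-\log|t_{p,i}|$. On a neck the two coordinates $\zeta$ differ by a translation. Each $\Sigma_0(S)$ is a subset of $\Sigma_i$ for large $i$.

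As in \cite{sw17}, the bundle $E\to\Sigma_0^\times$ comes with frames over the ends, in which the connection on $\det E$ is trivial. An \textbf{induced bundle} $E_i\to\Sigma_i$ is obtained by identifying these frames near the middle of each neck through a $K$-valued transition function. If $K$ is simply connected, as for $G=\SL(n,\C)$, this function is null-homotopic and can be taken to be the identity. In general it is part of the data to be found.

We call a solution $D$ on $\Sigma_0^\times$ a \textbf{limit} if for large $i$ there are solutions $D_i$ on induced bundles with $D_i\to D$ in $C^\infty(\Sigma_0(S))$ for all $S$. Convergence modulo gauge on each $\Sigma_0(S)$ is enough, by a diagonal argument. Indeed, a gauge transformation over $\Sigma_0(S)$ extends to $\Sigma_0^\times$, and applying it only changes the transition functions.

\subsection{Model solutions}\label{ss:model}

A \textbf{model pair} $(u,C)$ consists of an element $u\in K$ and a normal matrix $C$ commuting with $u$, such that
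\[
a_0=C+C^*\quad\text{and}\quad b_0=i(C-C^*)
\]
lie in $\mf m$. Its \textbf{type} is its $K$-conjugacy class. Choose $\alpha\in\mf k$ with $e^{-2\pi\alpha}=u$. If $a(\tau),b(\tau)\in\mf g$ commute with $u$, then
\begin{equation}\label{eq:Dab}
D[a,b]=e^{-\alpha\vartheta}\cdot\big(d+(a_0+a)\,d\tau+(b_0+b)\,d\vartheta\big)
\end{equation}
is a single-valued connection on the cylinder. We call $D[0,0]$ the \textbf{model solution}. Its unitary part is flat with holonomy $u$, and its Higgs field is $C\,d\zeta$ in a parallel frame. Up to gauge equivalence it depends only on the type.

The holonomy of $D[0,0]^\xi$ is the normal matrix
\[
M_\xi=u\exp\big(-2\pi i(\xi C-\bar\xi C^*)\big).
\]
A joint eigenvalue $(\upsilon,\lambda)$ of $(u,C)$ gives the eigenvalue $m_\xi(\upsilon,\lambda)=\upsilon e^{4\pi\operatorname{Im}(\xi\lambda)}$ of $M_\xi$. On any finite subset of $\U(1)\times\C$ the map $m_\xi$ is injective for all but finitely many $\xi$. We call $\xi$ \textbf{generic} if $m_\xi$ is injective on the set of joint eigenvalues. In that case there are functions $f_1,f_2,f_3$, locally constant near the spectrum of $M_\xi$, with
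\[
f_1(M_\xi)=u,\qquad f_2(M_\xi)=C,\qquad f_3(M_\xi)=C^* .
\]
They can be applied to nearby matrices by the holomorphic functional calculus. It follows that the centralizer $L$ of $M_\xi$ in $G$ is the centralizer of $u$, $C$ and $C^*$. Hence $L$ is stable under adjoints and $L=K_L\exp(\mf l\cap\mf m)$, where $K_L=K\cap L$ and $\mf l$ is the Lie algebra of $L$.

\begin{lemma}\label{lem:slice}
Let $\xi$ be generic. Every $M\in G$ close to $M_\xi$ can be written as
\begin{equation}\label{eq:slice}
M=qM_\xi e^{-2\pi Y}q^{-1},\qquad q\in G,\quad Y\in\mf l,
\end{equation}
where $(q,Y)\to(1,0)$ as $M\to M_\xi$. If $f$ is locally constant near the spectrum of $M_\xi$, then $f(M)=qf(M_\xi)q^{-1}$. If two such elements $M,M'$ are conjugate in $G$, then $Y,Y'$ are conjugate under $L$.
\end{lemma}

\begin{proof}
Since $\operatorname{Ad}M_\xi$ is semisimple, $\mf g=\mf l\oplus(\operatorname{Ad}M_\xi^{-1}-1)\mf g$. So the right side of Eq.\ \eqref{eq:slice} is a submersion at $(1,0)$. As $Y$ is small and preserves the eigenspaces of $M_\xi$, we have $f(M_\xi e^{-2\pi Y})=f(M_\xi)$. Therefore an element conjugating $M_\xi e^{-2\pi Y}$ to $M_\xi e^{-2\pi Y'}$ commutes with $u,C,C^*$ and lies in $L$. It then conjugates $e^{-2\pi Y}$ to $e^{-2\pi Y'}$, and we take principal logarithms.
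\end{proof}

\begin{lemma}\label{lem:model}
\textup{(i)} A solution on $\R\times S^1$ for which $\varphi$ has bounded eigenvalues is gauge equivalent to a model solution.

\textup{(ii)} Let $D_j,D_j'$ be solutions on $[0,3]\times S^1$ converging to the models of $(u,C)$ and $(u',C')$. Suppose that the holonomies of $D_j^\xi$ and $(D_j')^{\xi}$ are conjugate in $G$ for all $j$ and $\xi$. Then the two pairs have the same type.
\end{lemma}

\begin{proof}
(i) By Lemma \ref{lem:compact}(i) and Eq.\ \eqref{eq:bochner}, $|\varphi|^2$ lifts to a bounded subharmonic function on $\C$, so it is constant. Hence $\varphi$ is parallel and normal, and $A$ is flat. Let $u$ be the holonomy of $A$ and $C$ the value of $\varphi$ at a point.

(ii) Choose $\xi$ so that $m_\xi$ is injective on the union of the two sets of joint eigenvalues. The same functions $f_1,f_2,f_3$ then serve for both pairs. Applying them to the two holonomies for one large $j$, we obtain from Lemma \ref{lem:slice} an element $h\in G$ which conjugates $(u,C,C^*)$ to $(u',C',C'^*)$. Taking adjoints shows that $h^*h$ commutes with $u$ and $C$. Thus $h(h^*h)^{-1/2}\in K$ conjugates $(u,C)$ to $(u',C')$.
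\end{proof}

\subsection{Tame solutions and compactness}\label{ss:tame}

We need only the following weak form of the asymptotics in \cite{si90}. It defines the pairs $(u_{p,\pm},C_{p,\pm})$. Condition (M) says that their types agree.

\begin{proposition}\label{prop:type}
Let $D$ satisfy (T). On each end, the restrictions of $D$ to $[S,S+3]\times S^1$ converge modulo gauge in $C^\infty$, as $|S|\to\infty$, to a model solution. Its type is uniquely determined.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:compact} and \ref{lem:model}(i), every sequence of translates going out along the end has a subsequence converging modulo gauge to a model. The holonomies of the flat connection $D^\xi$ around the circles of the end are all conjugate. By Lemma \ref{lem:model}(ii), all these models have the same type.
\end{proof}

\begin{proposition}\label{prop:necessary}
Let $D_i$ be solutions on induced bundles over $\Sigma_i$. If the eigenvalues of $\Phi_i$ are uniformly bounded on $\Sigma_0(0)$, then a subsequence converges modulo gauge in $C^\infty_{\mathrm{loc}}(\Sigma_0^\times)$. Every limit satisfies (T), (M) and (H).
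\end{proposition}

\begin{proof}
On a neck the functions $\Tr\varphi_i^j$, $j\le n$, are holomorphic. By the maximum principle the eigenvalues of $\varphi_i$ are uniformly bounded on the whole neck. This gives the subsequence, by Lemma \ref{lem:compact}.

If $D_i\to D$, the bound on $\Sigma_0(0)$ is automatic, and the same argument shows that $D$ satisfies (T). Let $s_i\to\infty$ sufficiently slowly. Then the restrictions of $D_i$ to the two bands at distance $s_i$ from the boundary of a neck converge modulo gauge to the two models of $D$ at $p$. Since $D_i^\xi$ is flat on the neck, its holonomies around these bands are conjugate, and Lemma \ref{lem:model}(ii) gives (M). For every $\xi$, the connections $D_i^\xi$ are approximations as required in (H).
\end{proof}

\subsection{Example: a cusp opposite a unitary connection}\label{ss:example}

Let $\Sigma_0$ consist of two tori meeting in a point, let $G=\SL(2,\C)$, and let $E$ be trivial. On the first punctured torus take the solution defined by the complete hyperbolic metric. Its holonomy around the cusp is parabolic with trace $-2$. Near the cusp, in a suitable coordinate and gauge, it equals $D[a,b]$ for the pair $(u,C)=(-1,0)$, where
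\[
a=\frac1{2\tau}\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
b=\frac1{\tau}\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]
On the second punctured torus take $\Phi=0$ and a flat $\SU(2)$-connection whose two generating holonomies anticommute. Its type is also $(-1,0)$.

By Theorem \ref{thm:main} this solution is a limit. Yet $\det\Phi\equiv0$, so (A1) and (A3) fail, and the model is approached only at the rate $1/|\log|z||$. The two holonomies at the node are not conjugate, so the flat connections do not extend to the closed surface.

Now replace the second torus by a sphere, carrying $\Phi=0$ and a projectively flat unitary connection of degree one. Its holonomy is again $-1$, so (T) and (M) still hold. But the neck of $\Sigma_i$ now bounds a disk, so every limit has scalar holonomy at the node. This excludes the cusp. Hence Theorem \ref{thm:main} fails without stability.

\section{Approximate solutions}\label{sec:approx}

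\subsection{Adjusting the holonomy}\label{ss:holonomy}

We first verify (H) in the two cases of Theorem \ref{thm:real}. For complex $G$ of rank $r$, let $\chi\colon G\to G\git G$ be the quotient by conjugation. For $\SL(n,\C)$ it is the characteristic polynomial. We use the following facts \cite{st65}. Each fiber of $\chi$ is a finite union of conjugacy classes, of dimension at most $\dim G-r$. The fiber through a regular semisimple element is a single class, and the corresponding values are dense. If $G$ is simply connected, then $G\git G\cong\C^r$.

\begin{proposition}\label{prop:open}
Let $G$ be complex. Let $X$ be a compact connected oriented surface of negative Euler characteristic with boundary loops $c_1,\dots,c_N$, $N\ge1$. Then the map
\[
\Hom(\pi_1X,G)\to(G\git G)^N,\qquad \rho\mapsto\big(\chi(\rho(c_l))\big)_{l},
\]
is open in the classical topology.
\end{proposition}

\begin{proof}
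Let $\gamma$ be the genus. The group $\pi_1X$ has generators $x_j,y_j,c_l$ subject to $\prod[x_j,y_j]\prod c_l=1$. Omitting $c_N$ shows that it is free of rank $m=2\gamma+N-1\ge2$. So representations lift to the universal cover $\tilde G$, and $G\git G$ is the quotient of $\tilde G\git\tilde G$ by a finite group. We may therefore assume that $G$ is simply connected, and then that it is simple. Put $d=\dim G$. Our map is a holomorphic map $G^m\to\C^{Nr}$. By Remmert's open mapping theorem \cite[\S3.10]{fi76}, it is open if each fiber $F$ has dimension at most $md-Nr$. We divide $F$ into two parts.

\setcounter{step}{0}
\begin{step}
\emph{Representations with image in a proper parabolic subgroup.}
Up to conjugacy there are finitely many maximal parabolic subgroups $P$. Each has codimension $e\ge r$. To see this, join the vertex of the Dynkin diagram which defines $P$ to any vertex, and add the simple roots along the path. This gives $r$ distinct roots of the unipotent radical of $P$.

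A fiber of $\chi$ meets a Borel subgroup $B\subseteq P$ in finitely many cosets of the unipotent radical of $B$. Since $P$ is the union of the $P$-conjugates of $B$, the fiber meets $P$ in a set of dimension at most $\dim P/B+\dim B-r=\dim P-r$. Applying this to $c_1,\dots,c_{N-1}$ gives
\[
\dim\big(F\cap\Hom(\pi_1X,P)\big)\le m(d-e)-(N-1)r .
\]
This set is invariant under $P$. The union of its $G$-conjugates therefore has dimension at most $md-(m-1)e-(N-1)r\le md-Nr$.
\end{step}

\begin{step}
\emph{The remaining representations.}
Such a $\rho$ centralizes no nonzero element of $\mf g$. Indeed, the centralizer of a nonzero element lies in a proper Levi subgroup if its semisimple part is nonzero, and in its Jacobson--Morozov parabolic otherwise. Let $\mc O_l$ be the conjugacy class of $\rho(c_l)$; only finitely many classes occur on $F$. Consider
\[
\Pi\colon G^{2\gamma}\times\mc O_1\times\dots\times\mc O_N\to G,\qquad \Pi=\prod[x_j,y_j]\prod c_l .
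\]
The orthogonal complement of the image of $d\Pi_\rho$, with respect to the Killing form, is the centralizer of $\rho$ in $\mf g$ \cite{we64}. So $\Pi$ is a submersion at $\rho$. Near $\rho$ the set $\Pi^{-1}(1)$ has dimension at most $2\gamma d+N(d-r)-d=md-Nr$.
\end{step}
The two bounds together prove the proposition.
\end{proof}

\begin{corollary}\label{cor:casea}
If $G$ is complex and $\Sigma_0$ is stable, then (T) and (M) imply (H).
\end{corollary}

\begin{proof}
Fix $\xi$ and $S$. By Proposition \ref{prop:type} and (M), $\chi$ takes the same value $v_p$ on the holonomies of $D^\xi$ around $\mc C_p^+$ and $\mc C_p^-$. Choose regular semisimple values $v_{p,\nu}\to v_p$. It suffices to find flat connections on $\Sigma_0(S)$, converging to $D^\xi$, for which $\chi$ takes the value $v_{p,\nu}$ on both holonomies at $p$.

Choose a frame over a component $X$ of $\Sigma_0(S)$. The trace-free part of $D^\xi$ has a holonomy representation $\rho\colon\pi_1X\to G$. The holonomy around an end is conjugate to $\rho(c_l)^{\pm1}$ times a central element of $G$ which does not depend on the connection. By Proposition \ref{prop:open} there are representations $\rho_\nu\to\rho$ which give the required values.

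To realize them, cut $X$ into a disk along disjoint arcs and use the dual free generators of $\pi_1X$. On a strip around an arc take a parallel frame and a transverse coordinate $x$. Add $\beta(x)Z\,dx$ to the connection, where $Z\in\mf g$ and $\beta$ is a bump function of integral one. This preserves flatness. It multiplies the holonomy of the dual generator by a fixed conjugate of $e^{-Z}$ and leaves the other generators unchanged. Thus $\rho_\nu$ is realized with parameters $Z\to0$.
\end{proof}

\begin{lemma}\label{lem:caseb}
Suppose that a solution satisfies $D-D[0,0]=O(e^{-\delta|\tau|})$ on an end. Then for generic $\xi$ the holonomy of $D^\xi$ is conjugate in $G$ to $M_\xi$. In particular (H) holds in case (b) of Theorem \ref{thm:real}.
\end{lemma}

\begin{proof}
The holonomy based at $(\tau,0)$ satisfies $M(\tau)=M_\xi+O(e^{-\delta|\tau|})$. Let $f_0$ be locally constant near the spectrum of $M_\xi$, with $f_0(M_\xi)=M_\xi$, and put $Z=M-f_0(M)$ for large $|\tau|$. By flatness $\dot Z=-[\omega,Z]$, where $\omega$ is the $d\tau$-component of $D^\xi$. Now
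\[
\omega=\xi f_2(M)+\bar\xi f_3(M)+O(e^{-\delta|\tau|}),
\]
and $Z$ commutes with all functions of $M$. Hence $|\dot Z|\le ce^{-\delta|\tau|}|Z|$. Since $Z\to0$, Gronwall's inequality forces $Z=0$. By Lemma \ref{lem:slice}, $M=f_0(M)=qM_\xi q^{-1}$. If (M) holds, then $D^\xi$ itself has conjugate holonomies at each node.
\end{proof}

\subsection{Interpolation along the neck}\label{ss:neck}

Fix a model pair for which $\xi=1$ is generic. For $a(\tau)\in\mf l\cap\mf m$ and $b(\tau)\in\mf l$, the terms $a_0,b_0$ in Eq.\ \eqref{eq:Dab} drop out of all commutators. Thus
\begin{equation}\label{eq:nahm}
D[a,b]\ \text{is flat}\iff\dot b+[a,b]=0,\qquad
|\mu(D[a,b])|=\big|\dot a+[b_{\mf k},b_{\mf m}]\big| .
\end{equation}
We first bring a connection close to the model into this form.

\begin{lemma}\label{lem:normal}
For every $\varepsilon>0$ there is $\eta>0$ with the following property. Let $D$ be flat on $[0,3]\times S^1$ with $\|D-D[0,0]\|_{C^2}<\eta$. Write its holonomy $M$ at $(0,0)$ as in Eq.\ \eqref{eq:slice}. Then $|Y|<\varepsilon$, and there is a flat connection $D'$ with $\mc E(D')<\varepsilon$ which equals $D$ for $\tau\le1$ and $D[0,Y]$ for $\tau\ge2$. The same holds with the two sides interchanged.
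\end{lemma}

\begin{proof}
On the universal cover let $F$ be the $D$-parallel matrix function with $F(0,0)=1$. The corresponding function for $D[0,Y]$ is $F_Y=e^{-\alpha\vartheta}e^{-a_0\tau-(b_0+Y)\vartheta}$. Under $\vartheta\mapsto\vartheta+2\pi$ they are multiplied on the right by $M$ and by $M_1e^{-2\pi Y}$ respectively. Hence $g=F_Yq^{-1}F^{-1}$ is single-valued, and $g\cdot D=D[0,Y]$. As $\eta\to0$ we have $(q,Y)\to(1,0)$ and $g\to1$ in $C^2$. Put $D'=\exp(\beta(\tau)\log g)\cdot D$ for a fixed cutoff function $\beta$. Then $D'\to D[0,0]$ in $C^1$, so $\mc E(D')\to0$.
\end{proof}

The two sides of a node will produce small elements $Y^\pm$ which are conjugate, but possibly only by a very large element of $L$. The next result shows that this affects the length of neck we need, but not the error.

\begin{proposition}\label{prop:nahm}
Let $Y^\pm\in\mf l$ be conjugate under $L$, with $|Y^\pm|<\varepsilon\le1$. For every sufficiently large $\ell$ there is a flat connection on $[0,\ell]\times S^1$ with $\mc E\le40\varepsilon$ which equals $D[0,Y^+]$ near $\tau=0$ and is gauge equivalent to $D[0,Y^-]$ near $\tau=\ell$.
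\end{proposition}

\begin{proof}
Write $Y^-=hY^+h^{-1}$ with $h\in L$. The space $K_L\backslash L$ is connected. It has a complete $L$-invariant metric for which a path $x=K_Lq$ has speed $|(\dot qq^{-1})_{\mf m}|$. On it consider the smooth function
\[
V(K_Lq)=|(qY^+q^{-1})_{\mf m}|^2\ge0 .
\]
By the direct method, the action $\int_1^{\ell-1}(|\dot x|^2+V(x))\,d\tau$ has a smooth minimizer $x$ among paths from $K_L$ to $K_Lh$. Along it $e=|\dot x|^2-V(x)$ is constant.

Compare $x$ with a path which rests at $K_L$ until time $\ell-2$ and then moves to $K_Lh$. This shows that the action of $x$ is at most $(\ell-2)|Y^+|^2+c$, with $c$ independent of $\ell$. The action is also at least $(\ell-2)e$. Hence $e\le\varepsilon^2$ for large $\ell$. At both endpoints $V\le\varepsilon^2$, so there
\begin{equation}\label{eq:speed}
|\dot x|\le\sqrt2\,\varepsilon .
\end{equation}

Lift $x$ to a path $q$ in $L$ with $q(1)=1$ and $a:=-\dot qq^{-1}\in\mf m$, and put $b=qY^+q^{-1}$. Then $\dot b+[a,b]=0$. Moreover $b(1)=Y^+$ and $b(\ell-1)=kY^-k^{-1}$ for some $k\in K_L$. Under a compactly supported variation $\delta q=sq$ with $s(\tau)\in\mf l\cap\mf m$, the terms $a_{\mf m}$ and $b_{\mf m}$ change by $-\dot s$ and $[s,b_{\mf k}]$. The first variation of the action is therefore $2\int\Tr\big(s(\dot a+[b_{\mf k},b_{\mf m}])\big)d\tau$. It vanishes, so $D[a,b]$ is an exact solution by Eq.\ \eqref{eq:nahm}.

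It remains to bring $a$ to rest. Smooth the nearest-point retraction $[0,\ell]\to[1,\ell-1]$ on two intervals of length $\sigma$ around its corners. We obtain a map $\theta$, which we choose with $\dot\theta$ monotone on each of these intervals. Replace $(a,b)$ by $(\dot\theta\,a\circ\theta,\,b\circ\theta)$. This preserves flatness. By Eq.\ \eqref{eq:speed}, each short interval contributes at most $2\pi\sqrt2\,\varepsilon+O(\sigma)$ to $\mc E$. Each of the two intervals where $\theta$ is constant contributes at most $2\pi\varepsilon^2$. For small $\sigma$ the total is less than $40\varepsilon$. Finally, $e^{-\alpha\vartheta}ke^{\alpha\vartheta}$ is single-valued and takes $D[0,Y^-]$ to $D[0,kY^-k^{-1}]$.
\end{proof}

\begin{proposition}\label{prop:approx}
Let $D$ be a solution satisfying (T), (M) and (H), the last with $\xi=1$. Let $S,\varepsilon>0$. For all large $i$ there is a flat connection $D_i^\app$ on an induced bundle over $\Sigma_i$ with
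\[
\mc E(D_i^\app)\le\varepsilon,\qquad \|D_i^\app-D\|_{C^0(\Sigma_0(S))}\le\varepsilon .
\]
\end{proposition}

\begin{proof}
By (M) we can use one model pair for both sides of each node. Let $\varepsilon'=\min\{1,\varepsilon/(1+42|\mf p|)\}$. Take $\eta$ from Lemma \ref{lem:normal} for $\varepsilon'$ and all these pairs, small enough for Lemma \ref{lem:slice} to apply. By Proposition \ref{prop:type} there is $R>S$ such that, in suitable gauges, $D$ is within $\eta/2$ of the model in $C^2$ on all bands $R\le|\tau|\le R+3$.

By (H) there is a flat connection $\tilde D$ on $\Sigma_0(R+3)$, as close to $D$ in $C^2$ as we wish, with conjugate holonomies at each node. We choose it within $\varepsilon$ of $D$, within $\eta$ of the models on the bands, and with $\mc E(\tilde D)<\varepsilon'$. Since $J_i\to J_0$, the last inequality also holds with respect to $J_i$ for large $i$.

Apply Lemma \ref{lem:normal} on each band. The resulting connection equals $\tilde D$ on $\Sigma_0(R+1)$. Near the boundary circles of $\Sigma_0(R+3)$ it is gauge equivalent to $D[0,Y_p^\pm]$, where $|Y_p^\pm|<\varepsilon'$. By Lemma \ref{lem:slice}, $Y_p^+$ and $Y_p^-$ are conjugate under $L$. None of these choices depends on $i$.

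The rest of $\Sigma_i$ consists of cylinders of lengths $T_{p,i}-2R-6\to\infty$. For large $i$ we fill them by Proposition \ref{prop:nahm}. The argument of $t_{p,i}$ plays no role, since a rotation changes $D[0,Y]$ by a constant gauge transformation in $K$. All pieces are joined by $K$-valued transition functions on the necks. These can be combined into one in the middle of each neck, without changing the frames over $\Sigma_0(R)$. So we obtain a flat connection on an induced bundle, and its error is at most $(1+42|\mf p|)\varepsilon'\le\varepsilon$.
\end{proof}

\section{Gluing theorem}\label{sec:gluing}

\subsection{From approximate to exact solutions}\label{ss:deform}

In this subsection $\Sigma$ is any closed Riemann surface, and $c$ denotes constants depending only on $n$. We start from the identity by which Corlette \cite{co88} showed that harmonic flat bundles are reductive.

\begin{lemma}\label{lem:cw}
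Let $\mathbf D=d_A+\Psi$ be any connection on a hermitian bundle over $\Sigma$, and let $\pi$ be the orthogonal projection onto a $\mathbf D$-invariant subbundle. Then $|[\mathbf D,\pi]|^2=2|d_A\pi|^2$ and
\[
\|d_A\pi\|_{L^2}^2=\int_\Sigma\Tr\big(\pi\,\mu(\mathbf D)\big).
\]
\end{lemma}

\begin{proof}
With respect to the subbundle and its orthogonal complement, $\mathbf D$ is upper triangular. If $\beta$ is its off-diagonal block, then
\[
[\mathbf D,\pi]=-\begin{pmatrix}0&\beta\\0&0\end{pmatrix},\qquad
d_A\pi=-\frac12\begin{pmatrix}0&\beta\\\beta^*&0\end{pmatrix}.
\]
So $-d_A\pi$ is the off-diagonal part of $\Psi$. Now integrate the identity $d\Tr(\pi\,{*\Psi})=\Tr(d_A\pi\wedge{*\Psi})+\Tr(\pi\,\mu(\mathbf D))$.
\end{proof}

The next estimate is the central one. It requires no bound on $s$.

\begin{proposition}\label{prop:key}
Let $D_1=e^s\cdot D_0$ with $s$ hermitian, and suppose that $\varepsilon:=\mc E(D_0)+\mc E(D_1)\le2$. Then for every holomorphically embedded unit disk $U\subset\Sigma$,
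\[
\|D_1-D_0\|_{L^1(U)}\le c\sqrt\varepsilon .
\]
\end{proposition}

\begin{proof}
Put $B=D_1-D_0$. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $s$; they are Lipschitz functions. Recall that the $L^2$ norm of a $1$-form is conformally invariant.

\setcounter{step}{0}
\begin{step}
\emph{A family of invariant subbundles.}
For $m\in\R$ let $h=e^{s-m}$. Then $D_1h=hD_0$, so the graph of $h$ in $E\oplus E$ is invariant under $\mathbf D=D_0\oplus D_1$. The orthogonal projection onto it is
\[
\pi_m=\begin{pmatrix}(1+h^2)^{-1}&Q\\Q&hQ\end{pmatrix},\qquad Q=h(1+h^2)^{-1}.
\]
Put $w_m=|[\mathbf D,\pi_m]|$. Since $|\pi_m|=\sqrt n$, Lemma \ref{lem:cw} gives
\begin{equation}\label{eq:wm}
\int_U w_m^2\le2\sqrt n\,\varepsilon\qquad\text{for every }m\in\R .
\end{equation}
\end{step}

\begin{step}
\emph{Pointwise bounds.}
We claim that almost everywhere on the set $\{m\le\lambda_j<m+1\}$, in an orthonormal eigenbasis of $s$,
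\begin{equation}\label{eq:pointwise}
|d\lambda_j|\le5w_m,\qquad |B_{jk}|,\,|B_{kj}|\le7w_m\quad(k\ge j).
\end{equation}
The upper left block of $\pi_m$ has eigenvalues $\phi(\lambda_j-m)$, where $\phi(x)=(1+e^{2x})^{-1}$. By Lemma \ref{lem:cw} its unitary covariant derivative has norm at most $w_m$. The ordered eigenvalues of a hermitian matrix are $1$-Lipschitz functions of the matrix, so $|d\phi(\lambda_j-m)|\le w_m$. Since $|\phi'|\ge\frac15$ on $[0,1]$, the first bound follows.

For the second, note that $[D_0,h]=-Bh$, and hence $[D_0,h^2]=-(Bh+hB)h$. The lower left block of $[\mathbf D,\pi_m]$ is therefore
\[
D_1Q-QD_0=h\,[D_0,(1+h^2)^{-1}]=Q(Bh+hB)Q .
\]
Put $x=e^{\lambda_j-m}\in[1,e]$ and $y=e^{\lambda_k-m}\ge x$. The $(j,k)$ and $(k,j)$ entries of this block are those of $B$ multiplied by
\[
\frac{xy(x+y)}{(1+x^2)(1+y^2)}\ge\frac{x}{1+x^2}\cdot\frac{y^2}{1+y^2}\ge\frac{e}{2(1+e^2)}>\frac17 .
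\]
This proves Eq.\ \eqref{eq:pointwise}.
\end{step}

\begin{step}
\emph{Summation over the levels.}
Let $m_j$ be a median of $\lambda_j$ on $U$, and set
\[
U_{j,l}=\{z\in U\mid m_j+l\le\lambda_j(z)<m_j+l+1\},\qquad l\in\Z .
\]
For $l\ge1$ the function $v=\min\{l,(\lambda_j-m_j)_+\}$ vanishes on at least half of $U$. By Eqs.\ \eqref{eq:wm} and \eqref{eq:pointwise}, applied to the $l$ sets $U_{j,0},\dots,U_{j,l-1}$, we have $\|dv\|^2_{L^2(U)}\le cl\varepsilon$. The Sobolev--Poincar\'e inequality on the disk gives
\[
l^6\,\big|\{\lambda_j\ge m_j+l\}\cap U\big|\le\|v\|_{L^6(U)}^6\le c(l\varepsilon)^3 .
\]
The same argument applies to $(m_j-\lambda_j)_+$. As $\varepsilon\le2$, we conclude that $|U_{j,l}|\le c(1+|l|)^{-3}$ for all $l\in\Z$.

Every entry of $B$ is covered by Eq.\ \eqref{eq:pointwise}, with $j$ the smaller of its two indices. By the Cauchy--Schwarz inequality and Eq.\ \eqref{eq:wm},
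\[
\int_U|B|\le c\sum_{j,l}\int_{U_{j,l}}w_{m_j+l}
\le c\sqrt\varepsilon\sum_{l\in\Z}(1+|l|)^{-3/2}.
\]
\end{step}
The series converges, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
We may assume $\mc E(D)>0$. We use the theorem of Donaldson and Corlette \cite{do87,co88}: if the holonomy of a flat connection on $\Sigma$, taken modulo scalars, has reductive Zariski closure, then a $G$-valued gauge transformation takes the connection to a solution.

To apply it we pass to the semisimplification. Among the parabolic subgroups of $G$, including $G$ itself, let $P$ be a minimal one containing the holonomy of $D$ modulo scalars. Its Lie algebra is the sum of the nonpositive eigenspaces of $\operatorname{ad}H$ for some $H\in\mf m$. Since $G=KP$ and $K\cap P$ centralizes $H$, the $D$-invariant reduction to $P$ turns $H$ into a hermitian endomorphism of $E$. As $\nu\to\infty$, the connections $e^{\nu H}\cdot D$ converge smoothly to a flat connection. Its holonomy is the projection of that of $D$ to the Levi factor of $P$, and is reductive because $P$ is minimal. (For $\SL(n,\C)$ this is the graded connection of a Jordan--H\"older filtration.)

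Hence there are $G$-valued gauge transformations $g_\nu$ such that $g_\nu\cdot D$ converges smoothly to a solution $D_\infty$. Write $g_\nu=k_\nu e^{s_\nu}$, where $k_\nu$ is $K$-valued and $s_\nu$ is hermitian. Then $\mc E(e^{s_\nu}\cdot D)=\mc E(g_\nu\cdot D)\to0$. For large $\nu$, Proposition \ref{prop:key} gives
\[
\|k_\nu^{-1}\cdot D_\infty-D\|_{L^1(U)}\le c\,\|D_\infty-g_\nu\cdot D\|_{L^2(\Sigma)}+c\,\mc E(D)^{1/2}
\]
for all $U$. Take $D'=k_\nu^{-1}\cdot D_\infty$ with $\nu$ large.
\end{proof}

To see that the exponent is optimal, take $D=d+\sigma N\,dz$ on a torus, with $N\neq0$ nilpotent and $\sigma>0$ small. Then $\mc E(D)=O(\sigma^2)$ and $\varphi=\sigma N/2$. By Eq.\ \eqref{eq:bochner} every solution on the torus has a normal Higgs field. So it differs from $D$ at each point by at least a fixed multiple of $\sigma$.

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:real}]
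Necessity is Proposition \ref{prop:necessary}. Cases (a) and (b) are Corollary \ref{cor:casea} and Lemma \ref{lem:caseb}. It remains to show that a solution $D$ satisfying (T), (M) and (H) is a limit. Since $D$ is a limit if and only if $D^\xi$ is, we may assume that (H) holds with $\xi=1$.

\setcounter{step}{0}
\begin{step}
\emph{Convergence in $L^1_{\mathrm{loc}}$.}
Fix $S$. Cover $\Sigma_0(S)$ by finitely many $J_i$-holomorphic disks which converge smoothly to $J_0$-holomorphic disks. By Proposition \ref{prop:approx} and Theorem \ref{thm:estimate}, for each $0<\varepsilon\le1$ and all large $i$ there is a solution $D_i$ on an induced bundle with
\[
\|D_i-D\|_{L^1(\Sigma_0(S))}\le c_S\sqrt\varepsilon .
\]
Here $c_S$ is independent of $i$ and $\varepsilon$. Choose $\varepsilon$ so that the right side is at most $1/S$, and let $S\to\infty$ sufficiently slowly with $i$. We obtain solutions $D_i$, for all large $i$, with $D_i\to D$ in $L^1_{\mathrm{loc}}(\Sigma_0^\times)$.
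\end{step}

\begin{step}
\emph{Smooth convergence.}
In the disks above, the functions $|\Tr\varphi_i^j|^{1/j}$, $j\le n$, are subharmonic and bounded in $L^1$. By the mean value inequality the eigenvalues of $\Phi_i$ are locally uniformly bounded. By Lemma \ref{lem:compact}, any subsequence has a further subsequence for which $k_i\cdot D_i\to D_\infty$ in $C^\infty_{\mathrm{loc}}$, with $K$-valued gauge transformations $k_i$.

Let $\omega_i$ and $\omega_i'$ be the connection forms of $D_i$ and $k_i\cdot D_i$ in a fixed frame. Then
\[
dk_i=k_i\omega_i-\omega_i'k_i .
\]
So $k_i$ is bounded in $W^{1,1}_{\mathrm{loc}}$, and a subsequence converges almost everywhere to a $K$-valued map $k$. By dominated convergence $dk=k\omega-\omega_\infty k$ weakly, where $\omega$ and $\omega_\infty$ are the smooth connection forms of $D$ and $D_\infty$. Hence $k$ is smooth, $k\cdot D=D_\infty$, and $k^{-1}k_i\cdot D_i\to D$ in $C^\infty_{\mathrm{loc}}$.
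\end{step}

The initial subsequence was arbitrary. So for all $S$ and $l$ the distance $\inf_k\|k\cdot D_i-D\|_{C^l(\Sigma_0(S))}$ tends to zero along the whole sequence. By a diagonal choice of gauges and the last paragraph of \S\ref{ss:family}, $D$ is a limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every connected complex semisimple group has an embedding as in \S\ref{ss:equations}. Since $J_i\to J_0$, smooth convergence of $D_i$ is equivalent to smooth convergence of $(A_i,\Phi_i)$. The assertion is therefore Theorem \ref{thm:real} in case (a).
\end{proof}

\begin{thebibliography}{99}

\bibitem{bbn16} V.~Balaji, P.~Barik and D.~S.~Nagaraj, \emph{A degeneration of moduli of Hitchin pairs}, Int. Math. Res. Not. (2016), 6581--6625.

\bibitem{bibo04} O.~Biquard and P.~Boalch, \emph{Wild non-abelian Hodge theory on curves}, Compos. Math. \textbf{140} (2004), 179--204.

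\bibitem{bg89} L.~Boccardo and T.~Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. \textbf{87} (1989), 149--169.

\bibitem{co88} K.~Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. \textbf{28} (1988), 361--382.

\bibitem{cbs06} W.~Crawley-Boevey and P.~Shaw, \emph{Multiplicative preprojective algebras, middle convolution and the Deligne--Simpson problem}, Adv. Math. \textbf{201} (2006), 180--208.

\bibitem{do84} S.~K.~Donaldson, \emph{Nahm's equations and the classification of monopoles}, Comm. Math. Phys. \textbf{96} (1984), 387--407.

\bibitem{do87} S.~K.~Donaldson, \emph{Twisted harmonic maps and the self-duality equations}, Proc. London Math. Soc. \textbf{55} (1987), 127--131.

\bibitem{fi76} G.~Fischer, \emph{Complex analytic geometry}, Lecture Notes in Math. 538, Springer, 1976.

\bibitem{hi87} N.~J.~Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. \textbf{55} (1987), 59--126.

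\bibitem{hk14} J.~H.~Hubbard and S.~Koch, \emph{An analytic construction of the Deligne--Mumford compactification of the moduli space of curves}, J. Differential Geom. \textbf{98} (2014), 261--313.

\bibitem{ky18} G.~Kydonakis, \emph{Model Higgs bundles in exceptional components of the $\mathrm{Sp}(4,\R)$-character variety}, arXiv:1805.10497.

\bibitem{ky21} G.~Kydonakis, \emph{From hyperbolic Dehn filling to surgeries in representation varieties}, arXiv:2105.14948.

\bibitem{mo07} T.~Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules}, Mem. Amer. Math. Soc. \textbf{185} (2007).

\bibitem{si88} C.~T.~Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988), 867--918.

\bibitem{si90} C.~T.~Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. \textbf{3} (1990), 713--770.

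\bibitem{si92} C.~T.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992), 5--95.

\bibitem{st65} R.~Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES \textbf{25} (1965), 49--80.

\bibitem{sw17} J.~Swoboda, \emph{Moduli spaces of Higgs bundles on degenerating Riemann surfaces}, Adv. Math. \textbf{322} (2017), 637--681; arXiv:1507.04382.

\bibitem{uh82} K.~Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

\bibitem{uy86} K.~Uhlenbeck and S.-T.~Yau, \emph{On the existence of Hermitian-Yang-Mills connections in stable vector bundles}, Comm. Pure Appl. Math. \textbf{39} (1986), S257--S293.

\bibitem{we04} K.~Wehrheim, \emph{Uhlenbeck compactness}, European Mathematical Society, 2004.

\bibitem{we64} A.~Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. \textbf{80} (1964), 149--157.

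\bibitem{wh16} J.~P.~Whang, \emph{Global geometry on moduli of local systems for surfaces with boundary}, arXiv:1612.02518.

\bibitem{wo91} M.~Wolf, \emph{Infinite energy harmonic maps and degeneration of hyperbolic surfaces in moduli space}, J. Differential Geom. \textbf{33} (1991), 487--539.

\end{thebibliography}
\end{document}
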